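\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Reg}{\textsf{Reg}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Iterated Stochastic Convolutions -- Simulation at Subpolynomial Cost\\ and Schemes of Arbitrary Order for SPDEs}
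\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Taylor schemes of high order for parabolic stochastic partial differential equations contain iterated It\^o integrals in which the semigroup stands between the integrators. We show that such integrals of any fixed multiplicity can be simulated jointly, with $L^p$-error $\eps$ under a coupling, at cost $\Oo(\eps^{-\delta})$ for every $\delta>0$. The cost is polynomial in the number of integrals and polylogarithmic in the stiffness. This yields schemes of arbitrarily high effective order for semilinear parabolic equations with smooth coefficients, driven by a $Q$-Wiener process whose eigenvalues decay faster than any power. We assume no commutativity, no ellipticity and no compatibility of the coefficients with the boundary conditions. The result also covers stochastic Volterra equations with an arbitrarily small Hurst index. The main tool is an invariance principle of arbitrary order for polynomial maps that needs no non-degeneracy condition.
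\end{abstract}

\section{Introduction}

How accurately a stochastic differential equation can be simulated at a given cost depends on which iterated integrals of the noise one can generate. Consider first a stochastic ordinary differential equation (SODE)
\[
 \mathrm{d}X_t=a(X_t)\dd t+\sum_{j=1}^K b^j(X_t)\dd\beta^j_t
\]
with non-commutative noise. A method based on $N$ values of the Brownian path has in general a root mean-square error of at least $cN^{-1/2}$ \cite{CC}, and $N$ linear functionals do no better \cite{Di}. The series of Kloeden, Platen and Wright \cite{KPW} and of Kuznetsov \cite{Ku} use information of this kind.

Wiktorsson \cite{Wi} passed this barrier by generating random variables that can be \emph{coupled} closely with the twofold integrals; see also \cite{MR}. With the Milstein scheme this gives the effective order $2/3$ \cite{KR}, where effective order means the order with respect to the total cost. Davie \cite{Da} obtained higher orders for non-degenerate SODEs from couplings based on Edgeworth expansions, and Zhang \cite{Zh} studied such couplings for triple integrals. Uniformly elliptic SODEs can now be sampled exactly at finite expected cost \cite{BJL}.

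Much less is known for a stochastic partial differential equation (SPDE)
\begin{equation}\label{SPDE}
 \mathrm{d}X_t=\big(AX_t+F(X_t)\big)\dd t+B(X_t)\dd W_t .
\end{equation}
Leonhard and R\"o\ss ler \cite{LR} carried the algorithms of \cite{KPW,Wi} over to $Q$-Wiener processes. This made the Milstein scheme of Jentzen and R\"ockner \cite{JR} available for non-commutative noise, with a temporal order below $1$ \cite{vHR}. The Wagner--Platen type scheme in \cite{BJK} has order below $3/2$, and its implementation relies on commutativity. The recent improvements in \cite{DGK,AGK} concern additive noise.

Taylor expansions of \eqref{SPDE} are known to every order \cite{JK}, but they contain terms such as
\begin{equation}\label{Conv}
 \int_0^h e^{A(h-s)}B'(x)\Big(\int_0^s e^{A(s-r)}B(x)\dd W_r\Big)\dd W_s
\end{equation}
and their analogues of higher multiplicity. One can remove the semigroup from \eqref{Conv} by a further expansion if the coefficients preserve the domains of high powers of $A$. This fails already for the Dirichlet heat equation with a noise coefficient that does not vanish at the boundary. One may instead subdivide $[0,h]$ until the semigroup is resolved. For accuracy $\eps$, however, the spectrum of $A$ matters up to a power of $1/\eps$, so this reduces the effective order again.

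The obstacle is more severe for stochastic Volterra equations with kernel $t^{H-1/2}$, which occur in rough volatility models with $H$ near $0.1$. The Euler scheme has order $H$ there \cite{RTY}, and a matching barrier for equidistant observations is proved in \cite{NS}. The kernel is well approximated by short exponential sums \cite{Ha,BB}, but the resulting SODE is extremely stiff.

We remove this obstacle. Theorem~\ref{Thm1} shows that $D$ iterated integrals of fixed multiplicity, with exponential weights whose rates have modulus at most $\Lambda$, can be simulated with error $\eps$ at cost
\[
 C\big(D\log(2+\Lambda)\big)^{C}\eps^{-\delta}
\]
for any $\delta>0$. The essential point is the logarithmic dependence on $\Lambda$. Theorem~\ref{Thm2} and Corollary~\ref{Cor} deduce that parabolic SPDEs and singular Volterra equations can be simulated with \emph{arbitrarily high effective order}, provided that the coefficients are smooth and the eigenvalues of $Q$ decay rapidly. As in \cite{Wi} and in the second algorithm of \cite{LR}, errors are measured under a coupling. To our knowledge, no method of arbitrary effective order was known for either class of equations in this generality.

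The integrals in question satisfy many exact and approximate polynomial relations, so their joint law is degenerate and the usual Edgeworth arguments do not apply. We use Theorem~\ref{Repl} in their place. It says that, among sufficiently many independent inputs of a polynomial map, one can always find one that may be replaced by a discrete variable with an error of arbitrarily high order.

Several ideas are borrowed. The discrete variables are cubature formulas in the sense of \cite{LV}, compressed by recombination \cite{LL}. Replacing inputs one at a time is Lindeberg's method, as in \cite{MOO}, and the role of small contractions and influences goes back to \cite{dJ}. Kane \cite{Ka1,Ka2} showed that moment matching gives errors of arbitrary order for a Gaussian polynomial once it has been decomposed into non-singular pieces; see also \cite{DS}. We need a decomposition whose size is polynomial in the number of polynomials. For this we regularize each degree only relative to the lower degrees, as Lampert and Ziegler \cite{LZ} do in an algebraic setting, and we apply this to gradients rather than to functions. Termination follows from a determinant argument like that for outlier removal in \cite{DV}.

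\section{Simulation of Iterated Stochastic Convolutions}\label{Sec2}

Let $\beta^1,\beta^2,\ldots$ be independent Brownian motions and put $\beta^0_t=t$. A \emph{word} of length $r\ge0$ is a sequence $w=(\lambda_0,j_1,\lambda_1,\ldots,j_r,\lambda_r)$ of \emph{rates} $\lambda_i\in\mathbb{C}$ and indices $j_i\in\mathbb{N}_0$. Its iterated stochastic convolution is
\[
 I_w(s,t)=\int_{s<s_1<\dots<s_r<t}
 e^{-\lambda_0(s_1-s)-\lambda_1(s_2-s_1)-\dots-\lambda_r(t-s_r)}
 \dd\beta^{j_1}_{s_1}\cdots\mathrm{d}\beta^{j_r}_{s_r},
\]
with $I_{(\lambda_0)}(s,t)=e^{-\lambda_0(t-s)}$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$-norm. Vectors carry the Euclidean norm and matrices the Frobenius norm, unless stated otherwise.

Cost is counted in the real number model. An arithmetic operation, a comparison, an evaluation of an elementary function, and a uniform or normal random number each cost one unit. A singular value decomposition of an $N\times N$ matrix is charged $\Oo(N^3)$.

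Let $U$ be a separable Hilbert space and $W_t=\sum_{j\ge1}\sqrt{\eta_j}\,\beta^j_t\tilde e_j$ a $Q$-Wiener process in $U$, with $\eta_1\ge\eta_2\ge\dots\ge0$ and $\tr Q<\infty$. Let $W^K$ be the sum over $j\le K$. Let $E_0$ and $E_1$ be separable $2$-smooth Banach spaces, for instance Hilbert spaces or $L^r$-spaces with $2\le r<\infty$. We study the equation
\begin{equation}\label{Eq}
 X_t=x_0+\int_0^tS(t-s)F(X_s)\dd s+\int_0^tS(t-s)B(X_s)\dd W_s,\qquad t\in[0,1],
\end{equation}
with $x_0\in E_1$, under the following assumptions.
\begin{itemize}
\item[(A1)] The kernel $S(t)\in L(E_0,E_1)$ has a Laplace transform $R(z)$ that extends analytically to a sector $|\arg(z-z_0)|<\frac\pi2+2\vartheta$, where it satisfies $\|R(z)\|\le C|z-z_0|^{\alpha-1}$. Here $z_0\ge0$, $\vartheta\in(0,\frac\pi4)$ and $\alpha\in(0,\frac12)$.
\item[(A2)] The maps $F\colon E_1\to E_0$ and $B\colon E_1\to L(U,E_0)$ are infinitely often Fr\'echet differentiable, and each derivative of order at least one is bounded.
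\end{itemize}
Put $H=\frac12-\alpha$. Assumption (A1) gives $\|S(t)\|\le Ct^{-\alpha}$ on $(0,1]$. Picard iteration therefore yields a unique solution, with $\sup_t\|X_t\|_p<\infty$ for all $p$. There are two main examples.

\emph{Parabolic SPDEs.} Let $A$ generate an analytic semigroup on $E_0$, and let $E_1=D((z_0-A)^\alpha)$ with $z_0$ large. Then (A1) holds for $S(t)=e^{At}$ and $R(z)=(z-A)^{-1}$. The mild solution of \eqref{SPDE} with initial value $x_0\in D(A)$ solves \eqref{Eq} with $F+Ax_0$ in place of $F$.

This includes all systems
\[
 \mathrm{d}u=(\Delta u+f(u))\dd t+\sigma(u)\dd W
\]
on a smooth bounded domain in $\R^{d_0}$, with Dirichlet or Neumann conditions, where $f$ and the matrix $\sigma$ are smooth with bounded derivatives. Take $E_0=L^r$ with $r>\max(d_0,2)$, take $\alpha\in(\frac{d_0}{2r},\frac12)$ so that $E_1$ embeds into the continuous functions, and let $U$ be a Sobolev space embedded in $L^r$.

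\emph{Volterra equations.} Let $E_0=E_1$ be finite dimensional. The kernel $t^{H-1/2}$ satisfies (A1) for every $H\in(0,\frac12)$. So does a diagonal matrix of such kernels and constants, as used in rough volatility models.

\subsection{Algorithm 1}

Fix $h\in(0,1]$ and $D$ words of length at most $m$ whose rates satisfy $\re\lambda\ge0$ and $|\lambda|\le\Lambda$. Extend each word to length $m$ by zero rates and indices. Number the Brownian motions that occur by $1,\ldots,K$, where $K\le mD$.

Let $\Delta=2^{-L}h$. For an extended word and $g\in\R^K$, consider the upper bidiagonal matrix with diagonal entries $e^{-\lambda_i\Delta}$, $0\le i\le m$, whose entry $(i-1,i)$ is $\sqrt\Delta\,g_{j_i}$ if $j_i\geq1$ and $\Delta$ if $j_i=0$. Let $M(g)$ be the direct sum of these $D$ matrices. For independent standard normal vectors $g^{(i)}$, the product
\begin{equation}\label{Prod}
 \Pi=M(g^{(1)})\,M(g^{(2)})\cdots M(g^{(2^L)})
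\end{equation}
contains Riemann sums for all $I_w(0,h)$ among its entries. We want to sample $\Pi$ at a cost polynomial in $L$.

A \emph{block of level $l$} is a product of $2^l$ consecutive factors. Its diagonal is deterministic. The real and imaginary parts of the entries above the diagonals of its $D$ components form a vector $x\in\R^d$, $d=Dm(m+1)$, which is a polynomial of degree at most $m$ in the underlying normal variables. By triangularity, a product of $n$ blocks and any number of fixed matrices of the same shape is a polynomial of degree at most $m$ in the vectors $x_1,\ldots,x_n$ of the blocks.

We will replace blocks by discrete variables of the following kind. Let $x\colon\R^N\to\R^d$ be a polynomial map of degree at most $m$, and let $\gamma$ be the standard normal law on $\R^N$. For $b,g\in\R^N$, the curve $t\mapsto x(b\cos t+g\sin t)$ is a trigonometric polynomial of degree at most $m$. Let $\bx(b,g)$ be the vector of its values at $t=2\pi i/(2m+1)$, $0\le i\le2m$. All values and derivatives of the curve are linear functions of $\bx(b,g)$.

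A \emph{cubature formula of degree $k^*$ for $x$} consists of finitely supported probability measures $\pi$ and $\nu_b$, $b\in\supp\pi$, such that for all polynomials $P$ of degree at most $k^*$
\begin{align}
 \int P(\bx(b,g))\,\nu_b(\mathrm{d}g)&=\int P(\bx(b,g))\,\gamma(\mathrm{d}g)\qquad\text{for all }b\in\supp\pi,\label{C1}\\
 \iint P(\bx(b,g))\,\gamma(\mathrm{d}g)\,\pi(\mathrm{d}b)&=\iint P(\bx(b,g))\,\gamma(\mathrm{d}g)\,\gamma(\mathrm{d}b).\label{C2}
\end{align}
Its \emph{surrogate} is $\tilde x=x(g)$, where $b$ is drawn from $\pi$ and then $g$ from $\nu_b$. The surrogate has the correct moments up to order $k^*$. The auxiliary point $b$ will let us move from the surrogate to the true variable without leaving the range of $x$.

\begin{lma}[Cubature Formulas]\label{Cub}
The weights and the values $\bx(b,g)$ of cubature formulas of degree $k^*$ for the blocks of levels $0,\ldots,L$ can be computed at cost $C(L+1)d^{C}$, where $C=C(m,k^*)$.
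\end{lma}

The next theorem is not specific to matrix products. We write $\mathcal{W}_1$ for the Wasserstein distance of order one between the laws of two random vectors.

\begin{thm}[Replacement of a Block]\label{Repl}
For every $m$ there are exponents $a,a'$, and for all $m,k$ there are constants $k^*,C,\theta_0>0$, with the following property. Let $0<\theta\le\min(\theta_0,1/d)$ and $n=\lceil\theta^{-a}\rceil$. Let $g_1,\ldots,g_n$ be independent standard normal vectors of arbitrary dimensions. Let $x_c=x_c(g_c)\in\R^d$ and $\Phi\colon\R^{nd}\to\R^d$ be polynomial maps of degree at most $m$. Then there is an index $c$ such that
\[
 \mathcal{W}_1\big(\Phi(x_1,\ldots,x_n),\,\Phi(x_1,\ldots,\tilde x_c,\ldots,x_n)\big)
 \le C\theta^k\,\|\Phi(x_1,\ldots,x_n)\|_2
\]
whenever $\tilde x_c$ is an independent surrogate from a cubature formula of degree $k^*$ for $x_c$. The index can be computed at cost $\theta^{-a'}$ from the coefficients of $\Phi$ and the moments of $\bx_1,\ldots,\bx_n$ under $\gamma\otimes\gamma$ up to order $2m$.
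\end{thm}

The exponents $a,a'$ do not depend on $k$, which is the source of the arbitrary order. Given $L$, $k$ and $\theta$, with $n$ and $k^*$ as in the theorem, Algorithm~1 proceeds as follows.
\begin{sffamily}
\begin{enumerate}
\item Compute the cubature formulas of Lemma~\ref{Cub}. Regard \eqref{Prod} as a single open block of level $L$.
\item Repeat the following as long as some open block has positive level.
\begin{enumerate}
\item If fewer than $n$ blocks are open, split an open block of maximal level into two open halves.
\item Otherwise, write the whole product as a polynomial $\Phi$ in the $n$ open blocks. Compute the index $c$ of Theorem~\ref{Repl}. Close this block by replacing it with a fresh sample of its surrogate.
\end{enumerate}
\item Sample the remaining open blocks, which have level $0$, exactly. Multiply all blocks and read off the entries $\hat I_w$ that belong to the given words.
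\end{enumerate}
\end{sffamily}

\begin{thm}[Convergence for Algorithm 1]\label{Thm1}
For all $m\in\mathbb{N}$, $p\ge1$ and $\delta>0$ there is a constant $C$ such that the following holds. Given $h$ and $D$ words as above and $\eps\in(0,1)$, the parameters can be chosen so that Algorithm~1 has cost at most
\[
 C\big(D\log(2+\Lambda)\big)^C\eps^{-\delta}
\]
and its output can be coupled with the Brownian motions so that
\[
 \Big\|\Big(\sum_w|\hat I_w-I_w(0,h)|^2\Big)^{1/2}\Big\|_p\le\eps .
\]
\end{thm}

Lemma~\ref{Cub} and both theorems are proved in Section~\ref{Proofs}.

\subsection{Algorithm 2}

We now turn to \eqref{Eq}. The first step is the standard approximation of $S$ by quadrature of the Laplace inversion integral; see \cite{LPS}. With $z(s)=z_0+e^{s+\mathrm{i}(\pi/2+\vartheta)}$,
\[
 S(t)=2\re\int_\R f_t(s)\dd s,\qquad f_t(s)=\frac{1}{2\pi\mathrm{i}}\,e^{tz(s)}R(z(s))\,(z(s)-z_0).
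\]
For $|\operatorname{Im}s|\le\vartheta/2$ and $0<t\le1$ we have $\|f_t(s)\|\le C\exp(\alpha\re s-cte^{\re s})$. Hence the trapezoidal rule with step $1/\ell$ has error at most $Ce^{-c\ell}t^{-\alpha}$ \cite[Theorem~5.1]{TW}. The nodes with $|s|>\ell$ contribute at most $C(e^{-\alpha\ell}+e^{-H\ell})$ in $L^2(0,1)$. Taking $\ell$ proportional to $\log(1/\eps)$, we obtain a real kernel with
\begin{equation}\label{Shat}
 \hat S(t)=\sum_{\iota=1}^JS_\iota e^{-\lambda_\iota t},\qquad \int_0^1\|S(t)-\hat S(t)\|^2\dd t\le\eps^2 .
\end{equation}
Here $J\le C\log^2(2/\eps)$, $\re\lambda_\iota\ge-z_0$ and $|\lambda_\iota|+\|S_\iota\|\le C\eps^{-C}$. The terms occur in conjugate pairs, and each $S_\iota$ is a multiple of a value of $R$.

The second ingredient is that iterated convolutions form an algebra. If $w^-$ denotes $w$ without its last index and rate, then
\[
 \mathrm{d}I_w=-\lambda_rI_w\dd t+I_{w^-}\dd\beta^{j_r}_t .
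\]
By It\^o's product rule and induction, $I_wI_{w'}$ is a sum of integrals $I_{w''}$, whose number is bounded in terms of the lengths $r,r'$ of $w,w'$. Each $w''$ has length at most $r+r'$, and each of its rates is a rate of $w$ plus a rate of $w'$. Moreover, $\int_s^te^{-\lambda(t-u)}I_w(s,u)\dd\beta^j_u=I_{(w,j,\lambda)}(s,t)$.

Write $G=(F,B)$. For a process $\Psi=(\Psi^0,\Psi^1)$ in $E_0\times L(U,E_0)$, abbreviate $\Psi^0\dd s+\Psi^1\dd W^K_s$ by $\Psi\dd\bW^K_s$. Given $\eps$, $K$, an integer $q\geq1$ and a grid $t_i=ih$ with $1/h\in\mathbb{N}$, Algorithm~2 starts from $z_{0,\iota}=0$ and repeats the following steps.
\begin{sffamily}
\begin{enumerate}
\item Put $Z_i(t)=x_0+\re\sum_\iota e^{-\lambda_\iota(t-t_i)}S_\iota z_{i,\iota}$ and $\bar X_i=Z_i(t_i)$. Output $\hat X_i=\bar X_i$ if $\|\bar X_i\|\le1/\eps$, and $\hat X_i=0$ otherwise. Stop if $t_i=1$.
\item Let $G_i$ be the Taylor polynomial of $G$ of degree $q$ at $\bar X_i$. On $[t_i,t_{i+1}]$ define
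\[
 Y^0=Z_i,\qquad Y^{l+1}(t)=Z_i(t)+\int_{t_i}^t\hat S(t-s)\,G_i(Y^l(s))\dd\bW^K_s,\qquad \Psi_s=G_i(Y^q(s)).
\]
Use the product rule to compute the coefficients in
\[
 \int_{t_i}^{t_{i+1}}e^{-\lambda_\iota(t_{i+1}-s)}\Psi_s\dd\bW^K_s=\sum_wc_{i,\iota,w}\,I_w(t_i,t_{i+1}).
\]
\item Generate $(\hat I_{i,w})_w$ by a fresh run of Algorithm~1, and set
\[
 z_{i+1,\iota}=e^{-\lambda_\iota h}z_{i,\iota}+\sum_wc_{i,\iota,w}\,\hat I_{i,w}.
\]
\end{enumerate}
\end{sffamily}

Step~2 manipulates coefficients only and involves no sampling. With $m=(q+1)^{q+1}$, its words have length at most $m$, and their rates are sums of at most $m$ of the $\lambda_\iota$. Adding $mz_0$ to all rates multiplies the integrals by $e^{-mz_0h}$, so Algorithm~1 applies.

Besides scalar operations, Algorithm~2 uses \emph{vector operations}. These are a linear combination of two vectors, a norm, an application of some $R(z)$, and an evaluation of $F$, $B$ or one of their derivatives at given vectors. For an SPDE, applying $R(z)$ means solving one linear elliptic problem.

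\begin{thm}[Convergence for Algorithm 2]\label{Thm2}
Assume (A1) and (A2), and let $p\ge2$ and $\delta>0$. There are constants $C$ and $C_1$, with $C_1$ independent of $Q$, such that the following holds for all $K\in\mathbb{N}$ and all sufficiently small $\eps>0$. The parameters can be chosen so that Algorithm~2 uses at most $CK^{C_1}\eps^{-\delta}$ scalar and vector operations, and its output can be coupled with $W$ so that
\[
 \max_{0\le i\le1/h}\|X_{t_i}-\hat X_i\|_p\le C\eps+C\Big(\sum_{j>K}\eta_j\Big)^{1/2}.
\]
\end{thm}

The proof is given in Section~\ref{Proofs}.

\begin{cor}\label{Cor}
Assume (A1), (A2) and $\eta_j=\Oo(j^{-\rho})$ for every $\rho$. Then, for all $p\ge2$ and $\delta>0$, the solution $X_1$ can be simulated with $L^p(\Omega;E_1)$-error $\Oo(\eps)$ under a coupling by $\Oo(\eps^{-\delta})$ scalar and vector operations. For given $p$ and $\delta$, it is enough that the decay holds for one sufficiently large $\rho$.
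\end{cor}

\begin{proof}
Apply Theorem~\ref{Thm2} with $\delta/2$ and $K=\lceil\eps^{-2/(\rho-1)}\rceil$, where $\rho\ge1+4C_1/\delta$.
\end{proof}

The decay condition holds for finitely many Brownian motions, and for a smooth covariance kernel on the closure of a smooth bounded domain. For Volterra equations in finite dimensions, the count in the corollary is the total cost, with evaluations of the coefficients charged one unit. If $A$ is self-adjoint, its spectral Galerkin approximations satisfy (A1) with the same constants. The number of vector operations is then bounded independently of the spatial resolution.

\begin{remark}
Some decay of the $\eta_j$ is needed. Take $E_0=E_1=U$, $S(t)=e^{-t}$, $F=0$ and $B=\mathrm{Id}$. Then $X_1$ has covariance $cQ$, and every approximation in a fixed space of dimension $K$ has error at least $(c\sum_{j>K}\eta_j)^{1/2}$. Space-time white noise is not covered by our results. Also, the constants and the exponent $C_1$ grow very quickly as $\delta\to0$. The theorems determine what is possible asymptotically, and we do not claim that the algorithms are competitive at moderate accuracy.
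\end{remark}

\section{Proofs}\label{Proofs}

We use the following standard facts about polynomials of degree at most $s$ in a standard normal vector $y$; see \cite{Ja,Nu}. They hold for vector-valued polynomials as well, with constants that do not depend on any dimension. Hypercontractivity gives
\begin{equation}\label{Hyp}
 \|f\|_p\le C_{s,p}\|f\|_2,\qquad\text{hence}\qquad\big\|\,|f_1|\,|f_2|\,\big\|_2\le C_s\|f_1\|_2\|f_2\|_2 .
\end{equation}
The adjoint of the gradient is $\nabla^*V=\langle y,V\rangle-\operatorname{div}V$, and
\begin{equation}\label{Div}
 \|\nabla f\|_2\le\sqrt s\,\|f\|_2,\qquad\|\nabla^*V\|_2\le\sqrt{s+1}\,\|V\|_2 .
\end{equation}

\subsection{Cubature Formulas}

\begin{proof}[Proof of Lemma~\ref{Cub}]
Consider a finitely supported probability measure and an $N$-dimensional space of functions containing the constants. By Carath\'eodory's argument, the measure can be reduced to at most $N$ of its atoms without changing the integrals of these functions. One repeatedly moves the weights along a null vector of the constraints until one weight vanishes. The cost is polynomial in $N$ and the initial number of atoms.

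At level $0$, the vector $\bx$ is affine in $(b,g)$. We take for $\pi$ and all $\nu_b$ a measure on $\R^K$ with the normal moments up to order $k^*$. It is built from a one-dimensional Gauss--Hermite rule by adding one coordinate at a time and reducing after each addition.

A block of level $l+1$ is the product of two blocks of level $l$. Its vector $\bx$ is affine in each of their vectors $\bx',\bx''$. Thus $P(\bx)$ is a sum of products $P'(\bx')P''(\bx'')$ with $\deg P',\deg P''\le k^*$, and the measures $\pi\otimes\pi$ and $\nu_{b'}\otimes\nu_{b''}$ satisfy \eqref{C1} and \eqref{C2}.

Reduce each $\nu_{b'}\otimes\nu_{b''}$ with respect to the functions $g\mapsto P(\bx(b,g))$, where $b=(b',b'')$. Then reduce $\pi\otimes\pi$ with respect to the functions of $b$ in \eqref{C1}. Both spaces have dimension at most $Cd^{k^*}$. Only the weights and the values $\bx(b,g)$ are needed and stored, so each level costs at most $Cd^C$.
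\end{proof}

\subsection{Regularization of Gradients}\label{SecReg}

We work in the setting of Theorem~\ref{Repl}. In this subsection, constants depend only on $m$ unless indicated, and $\|\cdot\|=\|\cdot\|_2$.

Let $\cP_s$ be the space of random variables $P(x_1,\ldots,x_n)$ with $\deg P\le s$. For $0\le r<m$, let $\cV_r$ be the space of vector fields
\[
 \omega=\sum_{c=1}^n\sum_{i=1}^dP_{c,i}\,\nabla x_{c,i},\qquad P_{c,i}\in\cP_r,
\]
where $\nabla$ is the gradient in $(g_1,\ldots,g_n)$. The gradient of each component of $\Phi(x_1,\ldots,x_n)$ lies in $\cV_{m-1}$.

We write $\langle\omega,\omega'\rangle$ for the pointwise inner product. Orthogonality and distances refer to $\E\langle\omega,\omega'\rangle$. For $T\subset\{1,\ldots,n\}$, let $\omega^T$ be the part of the sum with $c\in T$, and put $\omega^c=\omega^{\{c\}}$. The fields $\omega^c$ are pointwise orthogonal.

A unit vector $\omega\in\cV_r$ is called \emph{$\kappa$-flat of degree $r$} if
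\begin{itemize}
\item[(F1)] $\|\omega^c\|\le\kappa$ for all $c$, and
\item[(F2)] $|\E[P\langle\omega,\zeta\rangle]|\le\kappa\|P\|\|\zeta\|$ for all $1\le s\le r$, $P\in\cP_s$ and $\zeta\in\cV_{r-s}$.
\end{itemize}

\begin{lma}\label{Flat}
There is $C_0=C_0(m)$ such that, if $\omega$ is $\kappa$-flat of degree $r$ and $\omega'\in\cV_{r'}$ is a unit vector with $r\le r'<m$, then
\[
 \dist\big(\langle\omega,\omega'\rangle,\cP_{r'-r}\big)\le Cd^{C_0}\kappa .
\]
\end{lma}

\begin{proof}
\emph{Bases.} For each $c$, apply the Gram--Schmidt process to the monomials in $x_c$ of degree less than $m$, in order of increasing degree and omitting dependent ones. Do the same for the fields (monomial)$\,\cdot\nabla x_{c,i}$, whose degree is that of the monomial. We call the results the scalar and vector \emph{factors} at $c$. There are at most $Cd^m$ of them.

A multi-index $\mu$ selects one factor for each $c$. Let $e_\mu$ be their product, $|\mu|$ the sum of their degrees, and $\supp\mu$ the set of $c$ whose factor is not the constant $1$. We call $\mu$ scalar if all its factors are scalar, and vectorial if exactly one is a vector.

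The scalar $e_\mu$ with $|\mu|\le s$ form an orthonormal basis of $\cP_s$ for $s<m$. The vectorial $e_\mu$ with $|\mu|\le r$ form one of $\cV_r$. Their supports have at most $m$ elements. Write $\omega=\sum\omega_\mu e_\mu$, and likewise for $\omega'$. Let $\sigma+\rho$ denote the union of two multi-indices with disjoint supports, and put $\omega_{\sigma+\rho}=0$ if the supports meet.

\emph{Influences.} Let $w_c$ be the sum of $\omega_\mu^2$ over all $\mu$ with $c\in\supp\mu$, and define $w'_c$ in the same way. The terms with the vector factor at $c$ sum to $\|\omega^c\|^2\le\kappa^2$. If $\sigma$ is scalar with support $\{c\}$, then $\zeta=\sum_\rho\omega_{\sigma+\rho}e_\rho$ lies in $\cV_{r-|\sigma|}$ or is zero, and $\E[e_\sigma\langle\omega,\zeta\rangle]=\|\zeta\|^2$. So $\|\zeta\|\le\kappa$ by (F2). Therefore
\begin{equation}\label{Infl}
 w_c\le Cd^m\kappa^2,\qquad\sum_cw'_c\le m .
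\end{equation}
Taking $P=1$ and $s=1$ in (F2) also gives
\begin{equation}\label{Low}
 \sum_{|\rho|<r}\omega_\rho^2\le\kappa^2 .
\end{equation}

\emph{Contractions.} Consider the matrix $(\omega_{\sigma+\rho})$, where $\sigma$ is scalar with nonempty support and $\rho$ is vectorial. We claim that
\begin{equation}\label{Op}
 \|(\omega_{\sigma+\rho})\|_{\mathrm{op}}\le C\kappa .
\end{equation}
It suffices to treat the rows with $|\sigma|=s$, for which only $|\rho|\le r-s$ matters. Let $(u_\sigma)$ and $(v_\rho)$ be unit vectors, and let $A$ be a uniformly random subset of $\{1,\ldots,n\}$. Put
\[
 P=\sum_{\supp\sigma\subset A}2^{\#\supp\sigma}u_\sigma e_\sigma,\qquad
 \zeta=\sum_{\supp\rho\cap A=\emptyset}2^{\#\supp\rho}v_\rho e_\rho .
\]
Both have norm at most $2^m$. The average of $\E[P\langle\omega,\zeta\rangle]$ over $A$ is $\sum u_\sigma v_\rho\omega_{\sigma+\rho}$. Now (F2) gives \eqref{Op}.

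\emph{Expansion.} The product $\langle e_\mu,e_{\mu'}\rangle$ vanishes unless the two vector factors sit at the same index. At each $c\in\supp\mu\cap\supp\mu'$, write the product of the two factors as its mean plus a centred remainder. The mean is $1$ if the factors coincide and $0$ otherwise. The remainder has norm at most $C$ by \eqref{Hyp}. Multiply out, and collect in $\rho$ the common factors for which the mean was chosen. This gives
\begin{equation}\label{Exp}
 \langle\omega,\omega'\rangle=\sum_{\sigma,\sigma'}\Big(\sum_\rho\omega_{\sigma+\rho}\,\omega'_{\sigma'+\rho}\Big)U_{\sigma,\sigma'},
\end{equation}
where $U_{\sigma,\sigma'}$ is a product of independent centred variables, one for each index in $\supp\sigma\cup\supp\sigma'$. If these supports are disjoint, then $\sigma,\sigma'$ are scalar and $U_{\sigma,\sigma'}=e_{\sigma+\sigma'}$.

We have $\|U_{\sigma,\sigma'}\|\le C$. Variables $U_{\sigma,\sigma'}$ with different unions of supports are orthogonal, and at most $Cd^{2m^2}$ pairs have the same union. Hence the squared norm of any linear combination of them is at most $Cd^{2m^2}$ times the sum of the squared coefficients.

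We split \eqref{Exp} into four parts. Each multi-index has at most $2^m$ decompositions $\sigma+\rho$, which we use in the first three.
\begin{enumerate}
\item The supports of $\sigma$ and $\sigma'$ meet. By the Cauchy--Schwarz inequality and \eqref{Infl}, the squared coefficients sum to at most $C\sum_cw_cw'_c\le Cd^m\kappa^2$.
\item The supports are disjoint and that of $\sigma$ is nonempty. Applying \eqref{Op} for each $\sigma'$, we see that the squared coefficients sum to at most $C\kappa^2$.
\item The support of $\sigma$ is empty and $|\rho|<r$. The same bound follows from \eqref{Low}.
\item The support of $\sigma$ is empty and $|\rho|=r$. Then $|\sigma'|\le r'-r$, so this part belongs to $\cP_{r'-r}$.
\end{enumerate}
The lemma follows with $C_0=m^2+m$.
\end{proof}

We now fix the parameters. Define integers $a_{m-1},\ldots,a_0,a_{-1}$ downwards by
\[
 a_r=1+\sum_{j=r+1}^{m-1}(3a_j+2C_0+3),
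\]
let $a=a_{-1}+1$, and put
\[
 N_r=\theta^{-a_r},\qquad\kappa_r=\frac{\theta^{C_0+1}}{N_r},\qquad R_r=\frac{N_r}{\theta\kappa_r^2},\qquad\tau_r=\theta^{k4^{m-1-r}} .
\]
Then $N_r=\theta^{-1}\prod_{j>r}R_j$ and $\tau_{r-1}=\tau_r^4$. We may assume that $k$ is large in terms of $m$, and that $\theta_0$ is small in terms of $m$ and $k$. Only the thresholds $\tau_r$ depend on $k$.

Given finite sets $\cG_j\subset\cV_j$, define the linear spaces
\[
 \cM_r^-=\sum_{j<r}\ \sum_{\omega\in\cG_j}\cP_{r-j}\,\omega,\qquad\cM_r=\cM_r^-+\operatorname{span}\cG_r .
\]
We call $\cG_0,\ldots,\cG_r$ a \emph{regular system on $T$} if, for each $j\le r$, the set $\cG_j$ is orthonormal, is orthogonal to $\cM_j^-$, has at most $N_j$ elements, and consists of $\kappa_j$-flat fields of degree $j$ with $\omega=\omega^T$.

Let $\Gamma=(\langle\omega,\omega'\rangle)$ be the pointwise Gram matrix of a regular system. For $\omega\in\cG_j$ and $\omega'\in\cG_{j'}$ with $j\le j'$, the corresponding entry of $\Gamma-I$ is orthogonal to $\cP_{j'-j}$. By Lemma~\ref{Flat}, its norm is at most $C\theta/N_j$. For each $j$ there are at most $mN_j^2$ such pairs. Thus
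\begin{equation}\label{Gram}
 \|\Gamma-I\|\le C\theta .
\end{equation}
For coefficients $P=(P_\omega)$ in $\cP_m$, we have $|\E[P^{\mathsf T}(\Gamma-I)P]|\le C\theta\|P\|^2$ by \eqref{Hyp}. Consequently
\begin{equation}\label{Riesz}
 \sum_\omega\|P_\omega\|^2\le2\,\Big\|\sum_\omega P_\omega\,\omega\Big\|^2 .
\end{equation}

The following recursive procedure acts on a set $T$ and on lists $\cL_j$ of unit vectors in $\cV_j$. A call of $\Reg(r)$ repeats this round until it stops.
\begin{sffamily}
\begin{enumerate}
\item If $r>0$, call $\Reg(r-1)$. The lower lists then form a regular system on $T$.
\item Define $A\colon\R^{\cL_r}\to\cV_r$ by letting $Av$ be the component of $\sum_{\zeta\in\cL_r}v_\zeta\zeta^T$ orthogonal to $\cM_r^-$. Let $\cG_r$ consist of the left singular vectors of $A$ with singular values greater than $\tau_r$.
\item If all $\omega\in\cG_r$ are $\kappa_r$-flat, replace $\cL_r$ by $\cG_r$ and stop. Otherwise choose one violation. If (F1) fails at $c$, remove $c$ from $T$. If (F2) fails for unit vectors $P\in\cP_s$ and $\zeta\in\cV_{r-s}$, append $\zeta$ to $\cL_{r-s}$.
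\end{enumerate}
\end{sffamily}

\begin{lma}\label{RegL}
Start $\Reg(m-1)$ with $T=\{1,\ldots,n\}$, at most $d$ unit vectors in $\cL_{m-1}$, and all other lists empty. It stops with a regular system on a set $T$ with $\#T\ge n-N_{-1}$, and
\[
 \dist(\zeta^T,\cM_{m-1})\le\theta^k
\]
for every $\zeta$ in the initial list. Its cost is at most $\theta^{-a'}$, where $a'$ depends only on $m$.
\end{lma}

\begin{proof}
Abort the whole computation if some call of $\Reg(r)$ exceeds $R_r$ rounds. Until then, the total number of rounds at levels above $r$ is at most $m\prod_{j>r}R_j\le N_r$. Hence $\cL_r$ always has at most $N_r$ elements, and at most $N_{-1}$ indices are removed from $T$.

We show by induction on $r$ that a call of $\Reg(r)$ causes no abort, and that at its end
\begin{equation}\label{Keep}
 \dist(\zeta^T,\cM_j)\le\tau_r\quad\text{for all $j\le r$ and all $\zeta$ that were in $\cL_j$ at its start.}
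\end{equation}
A call that stops leaves a regular system by construction.

\emph{Effect of a further call.} Let $r>0$. Suppose that the lower lists contain a regular system, and let $z$ belong to one of its spaces $\cM_j$, $j<r$, or to $\cM_r^-$. Now call $\Reg(r-1)$ again. Write $z=\sum P_\omega\omega$ and approximate each old $\omega$ by means of \eqref{Keep} for $r-1$. By \eqref{Hyp} and \eqref{Riesz}, the new set $T$ and the corresponding new space $\cM$ satisfy
\begin{equation}\label{Transfer}
 \dist(z^T,\cM)\le C\sqrt{N_0}\,\tau_r^4\,\|z\| .
\end{equation}

\emph{Proof of \eqref{Keep}.} For $j=r$, it follows from the definition of $\cG_r$. For $j<r$, the distance is at most $\tau_r^4$ after the first call of $\Reg(r-1)$. By \eqref{Transfer}, each further call adds at most $C\sqrt{N_0}\tau_r^4$. The total is at most $CR_r\sqrt{N_0}\tau_r^4\le\tau_r$, because $k$ is large.

\emph{Number of rounds.} The list $\cL_r$ does not change before the call stops. In step~2 put
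\[
 \mathcal{Z}=\cM_r^-\oplus\{\zeta\in\cV_r:\zeta^T=0\}.
\]
Then $Av$ is the component of $\sum v_\zeta\zeta$ orthogonal to $\mathcal{Z}$. We track the quantity $\log\det(\tau_r^2I+A^*A)$.

Suppose that $\omega=Av/\varsigma$ violates flatness, where $v$ is a right singular vector with singular value $\varsigma>\tau_r$. Let $z=\omega^c/\|\omega^c\|$ if (F1) fails, and $z=P\zeta$ if (F2) fails. In both cases $\|z\|\le C$ and $|\E\langle\omega,z\rangle|\ge\kappa_r$. Since $\omega\perp\mathcal{Z}$, the component of $z$ orthogonal to $\mathcal{Z}$ has norm between $\kappa_r$ and $C$. Its normalization $z'$ satisfies $|\E\langle\omega,z'\rangle|\ge\kappa_r/C$.

Define $A'$ like $A$, with $\mathcal{Z}'=\mathcal{Z}\oplus\R z'$ in place of $\mathcal{Z}$. Then $A'^*A'=A^*A-uu^{\mathsf T}$ with $u=A^*z'$. Therefore
\[
 \frac{\det(\tau_r^2I+A'^*A')}{\det(\tau_r^2I+A^*A)}
 =1-u^{\mathsf T}(\tau_r^2I+A^*A)^{-1}u
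 \le1-\frac{\varsigma^2(\E\langle\omega,z'\rangle)^2}{\tau_r^2+\varsigma^2}
 \le1-\frac{\kappa_r^2}{C}.
\]

Let $\mathcal{Z}''$ and $A''$ be the space and the map of the next round. If (F1) failed, then $z\in\mathcal{Z}''$. If (F2) failed, then $\dist(z,\mathcal{Z}'')\le C\tau_r^4$ by \eqref{Keep} for $r-1$. Together with \eqref{Transfer}, this shows that every unit vector of $\mathcal{Z}'$ is within
\[
 \epsilon=C\kappa_r^{-1}\sqrt{N_0}\,\tau_r^4
\]
of $\mathcal{Z}''$. For $r=0$ one even has $\mathcal{Z}'\subset\mathcal{Z}''$. It follows that $\|A''v\|\le\|A'v\|+\epsilon\sqrt{N_r}\,|v|$ for all $v$, and so
\[
 A''^*A''\le A'^*A'+3\epsilon N_rI .
\]
Passing from $A'$ to $A''$ thus raises the logarithm of the determinant by at most $3\epsilon N_r^2\tau_r^{-2}\le\tau_r$. For large $k$, this is negligible compared with $\kappa_r^2$.

Each unsuccessful round therefore lowers the tracked quantity by at least $\kappa_r^2/C$. The quantity ranges over an interval of length at most $N_r\log((1+N_r)/\tau_r^2)$. So there are at most $C_{m,k}N_r\kappa_r^{-2}\log(1/\theta)<R_r$ rounds, which completes the induction.

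\emph{Cost.} There are at most $N_{-1}$ rounds in total. Each consists of orthogonalizations and singular value decompositions in spaces of dimension at most $C(nd)^m$. In particular, (F2) is a bound on the largest singular values of $r$ matrices. By independence, all inner products reduce to numbers $\E[P(x_c)]$ and $\E[P(x_c)\langle\nabla x_{c,i},\nabla x_{c,j}\rangle]$ with $\deg P\le2m-2$. These are linear combinations of moments of $\bx_c$ of order at most $2m$, because the derivative of $x_c(b\cos t+g\sin t)$ at $t=0$ is $\nabla x_c(b)g$.
\end{proof}

\subsection{Replacement of a Block}

\begin{proof}[Proof of Theorem~\ref{Repl}]
Constants may now depend on $m$ and $k$. We write $\Phi$ also for the random vector $\Phi(x_1,\ldots,x_n)$.

\emph{Choice of the index.} Apply Lemma~\ref{RegL} to the normalized nonzero gradients of the components $\Phi_i$. Let $\cG$ be the union of the resulting regular system. By \eqref{Div} and \eqref{Riesz},
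\begin{equation}\label{Rep}
 (\nabla\Phi_i)^T=\sum_{\omega\in\cG}P_{i,\omega}\,\omega+\zeta_i,\qquad
 \sum_\omega\|P_{i,\omega}\|_2^2\le C\|\Phi_i\|_2^2,\qquad\|\zeta_i\|_2\le C\theta^k\|\Phi_i\|_2,
\end{equation}
with $P_{i,\omega}\in\cP_{m-1}$ and $\zeta_i\in\cV_{m-1}$. We have $\#\cG\le mN_0$ and $\#T\ge N_{-1}\ge mN_0\theta^{-2}$. Hence some $c\in T$ satisfies
\begin{equation}\label{Choice}
 \sum_{\omega\in\cG}\|\omega^c\|_2^2\le\theta^2 .
\end{equation}
This is the required index, and it is found within the stated cost after enlarging $a'$.

\emph{A compensating vector field.} Let $y$ collect all $g_{c'}$ with $c'\ne c$, and substitute
\[
 g_c=g(t)=b\cos t+g\sin t,\qquad0\le t\le\pi/2 .
\]
Write $\Phi_t$ for the resulting value of $\Phi$. We construct a small motion of $y$ that almost cancels the effect of $g(t)$ on $\Phi$. For now, norms refer to independent standard normal $b,g,y$. Then $g(t)$, its derivative $\dot g(t)$, and $y$ are independent and standard normal for each $t$.

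Let $v_t$ be the vector with entries $\langle\omega^c,\dot g(t)\rangle$, $\omega\in\cG$. Let $\Gamma_t^\circ$ be the Gram matrix of the fields $\omega^\circ=\omega^{T\setminus\{c\}}$. By \eqref{Choice}, \eqref{Gram} and \eqref{Hyp},
\[
 \|v_t\|_2\le\theta,\qquad\|\Gamma^\circ_t-I\|_2\le C\theta .
\]
Define a field in the $y$-directions by
\[
 V_t=-\sum_{\omega\in\cG}\xi_{t,\omega}\,\omega^\circ,\qquad\xi_t=\sum_{j=0}^{k-1}(I-\Gamma_t^\circ)^jv_t .
\]
Since $|V_t|^2=\xi_t^{\mathsf T}\Gamma_t^\circ\xi_t$, we get $\|V_t\|_2\le C\theta$ from \eqref{Hyp}. The vector $(\dot g(t),V_t)$ has components only in the directions that belong to $T$. Its inner products with the $\omega\in\cG$ form the vector
\[
 v_t-\Gamma_t^\circ\xi_t=(I-\Gamma_t^\circ)^kv_t .
\]
By \eqref{Rep} and \eqref{Hyp}, the residual $r_t=\partial_t\Phi_t+(V_t\cdot\nabla_y)\Phi_t$ satisfies
\begin{equation}\label{Resid}
 \|r_t\|_2\le C\theta^k\|\Phi\|_2 .
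\end{equation}

\emph{Transport of the weight.} Let $\nabla^*$ act on $y$ only, and define
\[
 u_t^{(0)}=1,\qquad u_t^{(j+1)}=-\int_t^{\pi/2}\nabla^*\big(u_s^{(j)}V_s\big)\dd s,\qquad u_t=\sum_{j=0}^ku_t^{(j)} .
\]
Then $u_{\pi/2}=1$, and $\|u_t^{(j)}\|_2\le C\theta^j$ by \eqref{Hyp} and \eqref{Div}. Moreover,
\begin{equation}\label{Resid2}
 r'_t:=\partial_tu_t-\nabla^*(u_tV_t)=-\nabla^*\big(u_t^{(k)}V_t\big),\qquad\|r'_t\|_2\le C\theta^k .
\end{equation}

Let $f\colon\R^d\to\R$ be smooth and $1$-Lipschitz with $f(0)=0$. For every fixed $(b,g)$, integration by parts in $y$ gives
\[
 \frac{\mathrm{d}}{\mathrm{d}t}\E_y[f(\Phi_t)u_t]=\E_y\big[u_t\,\langle\nabla f(\Phi_t),r_t\rangle+f(\Phi_t)\,r'_t\big].
\]
Consequently
\begin{equation}\label{Main}
 \big|\E_yf(\Phi_{\pi/2})-\E_y[f(\Phi_0)u_0]\big|\le\int_0^{\pi/2}\E_y\big[|u_t||r_t|+|\Phi_t||r'_t|\big]\dd t .
\end{equation}

\emph{Moment matching.} Fix a polynomial representative for each element of $\cP_s$ and $\cV_r$ used above. The variables $(b,g)$ enter the construction only through $x_c(g(s))$ and its derivative in $s$, and these are linear in $\bx_c(b,g)$. Hence $\Phi_t,u_t,r_t,r'_t$ are polynomials in $(\bx_c(b,g),y)$, of degree bounded in terms of $m$ and $k$. Let $k^*$ be twice this bound, and at least $2m$.

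Integrate \eqref{Main} against $\pi(\mathrm{d}b)\gamma(\mathrm{d}g)$ and against $\pi(\mathrm{d}b)\nu_b(\mathrm{d}g)$. By \eqref{C1} and \eqref{C2}, the four polynomials have the same $L^2$-norms under both laws as under the normal law. So the Cauchy--Schwarz inequality, \eqref{Resid} and \eqref{Resid2} bound the integrated right-hand side by $C\theta^k\|\Phi\|_2$ in both cases.

The variable $\Phi_0$ depends only on $b$ and $y$. For fixed $b$, the term $\E_y[f(\Phi_0)u_0]$ is therefore a polynomial in $\bx_c(b,g)$ of degree at most $k^*$. By \eqref{C1}, its two integrals coincide. The two integrals of $\E_yf(\Phi_{\pi/2})$ are the expectations of $f(\Phi)$ with the true block and with the surrogate. They differ by at most $C\theta^k\|\Phi\|_2$, and Kantorovich duality completes the proof.
\end{proof}

\subsection{Convergence for Algorithm 1}

\begin{proof}[Proof of Theorem~\ref{Thm1}]
We may assume that $p$ is an integer and that $k^*\ge2p$.

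\emph{Discretization.} For a word $w$ of length $r$, the entry $(0,r)$ of its component of $\Pi$ is an iterated integral with a piecewise constant kernel. This kernel and that of $I_w$ are bounded by $1$. They differ by at most $C\Lambda\Delta$, except where two variables lie in the same interval of the grid, which is a set of measure at most $C\Delta$. Since $h\le1$, the $L^2(\Omega)$-norm of an iterated integral is at most the $L^2$-norm of its kernel. By \eqref{Hyp}, the total discretization error in $L^p$ is at most $C\sqrt D(\Lambda\Delta+\sqrt\Delta)$. It is at most $\eps/2$ for
\[
 L=\big\lceil C\log\big(D(2+\Lambda)/\eps\big)\big\rceil .
\]
The same argument gives $\|\Pi\|_{2p}\le C\sqrt d$.

\emph{Replacements.} All splits at level $l+1$ precede those at level $l$, and at most $n$ blocks are open at any time. Hence there are at most $n$ splits per level, and at most $nL$ blocks are closed.

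Let $\Pi_s$ be the product after $s$ blocks have been closed, with fresh normal variables in all open blocks. We keep this sequence constant once step~2 has ended. Then $\Pi_0$ has the law of $\Pi$, and $\Pi_{nL}$ has the law of the output $\hat\Pi$. The product is affine in each block. So closing a block preserves its conditional moments up to order $k^*$, given the previous samples. Thus $\|\Pi_s\|_{2p}\le C\sqrt d$ for all $s$.

Apply Theorem~\ref{Repl} conditionally on the previous samples, take expectations, and sum over $s$. This gives
\[
 \mathcal{W}_1(\Pi,\hat\Pi)\le CnL\sqrt d\,\theta^k .
\]
Take an optimal coupling and extend it to the Brownian paths by the gluing lemma. The inequality $\E|\xi|^p\le(\E|\xi|)^{1/2}(\E|\xi|^{2p-1})^{1/2}$ yields
\begin{equation}\label{Lp}
 \|\Pi-\hat\Pi\|_p\le C\sqrt d\,\big(nL\sqrt d\,\theta^k\big)^{1/(2p)} .
\end{equation}

\emph{Parameters.} Put $\delta'=\delta/(2(a+a'+1))$, and choose $k$ with $(k-a-2)/(2p)\ge2+1/\delta'$. Let
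\[
 \theta=\min\big(\theta_0,\,1/d,\,1/L,\,\eps^{\delta'}\big).
\]
The right-hand side of \eqref{Lp} is then at most $C\theta^{1+1/\delta'}$, which is at most $\eps/2$ after decreasing $\theta_0$.

We may assume that $a'=a'(m)$ also covers the expansion of the product into the polynomial $\Phi$. By Lemma~\ref{Cub}, the total cost is at most
\[
 Cd^C\,nL\,\theta^{-a'}\le C(dL)^C\eps^{-\delta/2}\le C\big(D\log(2+\Lambda)\big)^C\eps^{-\delta}.\qedhere
\]
\end{proof}

\subsection{Convergence for Algorithm 2}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
Assume $\delta\le1$. Let $1/h=\lceil\eps^{-\delta/3}\rceil$ and $q=\lceil6/(\delta H)\rceil$. For small $\eps$ we then have $h^{Hq/2}\le\eps\le h^H$. Put $\bar\eps=\eps+(\sum_{j>K}\eta_j)^{1/2}$. An exponent $p'\ge2p$ is chosen below.

\emph{Basic estimates.} The Burkholder inequality in $2$-smooth spaces and the ideal property of $\gamma$-radonifying operators \cite{vNVW} give, for $r\ge2$ and deterministic operators $\mathsf k(s)$,
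\begin{equation}\label{BDG}
 \Big\|\int_0^t\mathsf k(s)\Psi_s\dd\bW^K_s\Big\|_r^2\le C_r(1+\tr Q)\int_0^t\|\mathsf k(s)\|^2\|\Psi_s\|_r^2\dd s .
\end{equation}
For integrals against $W-W^K$, the factor $1+\tr Q$ is replaced by $\sum_{j>K}\eta_j$.

The inversion integral gives $\|S(t)\|+t\|S'(t)\|\le Ct^{-\alpha}$. With \eqref{Shat}, it follows for $0\le h'\le h$ that
\begin{equation}\label{Mod}
 \int_0^h\|\hat S(t)\|^2\dd t+\int_0^{1-h'}\|\hat S(t+h')-\hat S(t)\|^2\dd t\le Ch^{2H}.
\end{equation}

\emph{Coupling and localization.} Let $A_{-1}=\Omega$, and let $A_i$ be the event that for all $j\le i$
\begin{equation}\label{Good}
 \|\bar X_j\|\le h^{-H/2},\qquad\max_\iota\|z_{j,\iota}\|\le h^{-H/2},\qquad\sup_{t\in[t_j,t_{j+1}]}\|Z_j(t)-\bar X_j\|\le h^{H/2}.
\end{equation}
The number of words in step~2 is $D\le C(KJ)^C$. Their coefficients arise from a bounded number of nested multilinear operations. By (A2) and the bounds after \eqref{Shat}, we therefore have $\|c_{i,\iota,w}\|\le(K/\eps)^C$ on $A_i$.

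Run Algorithm~1 with accuracy $\eps'=(\eps/K)^{C'}$ in $L^{p'}$. Couple each run with the increments of $W$ on its interval, independently for different intervals. Add $(\hat I_{i,w})_w$ to the filtration at time $t_{i+1}$. Then $W$ remains a $Q$-Wiener process, and $A_i$ is known at time $t_i$. For $C'$ large, independently of $p'$, the errors
\[
 \rho_{i,\iota}=\sum_wc_{i,\iota,w}\big(\hat I_{i,w}-I_w(t_i,t_{i+1})\big)
\]
satisfy $\sum_{i,\iota}(1+\|S_\iota\|)\|1_{A_i}\rho_{i,\iota}\|_{p'}\le\eps$. Unrolling step~3 gives, for $t\in[t_i,1]$,
\begin{equation}\label{Unroll}
\begin{split}
 z_{i,\iota}&=\int_0^{t_i}e^{-\lambda_\iota(t_i-s)}\Psi_s\dd\bW^K_s+\varrho_{i,\iota},\\
 Z_i(t)&=x_0+\int_0^{t_i}\hat S(t-s)\Psi_s\dd\bW^K_s+\varrho_i(t),
\end{split}
\end{equation}
where both remainders, multiplied by $1_{A_{i-1}}$, have $L^{p'}$-norm at most $C\eps$.

\emph{Local error.} The following bounds hold after multiplication by $1_{A_i}$, in every $L^r$ and uniformly on $[t_i,t_{i+1}]$. If $Y^l-\bar X_i=\Oo(h^{H/2})$, then $G_i(Y^l)=\Oo(h^{-H/2})$ by (A2) and \eqref{Good}. Then \eqref{BDG} and \eqref{Mod} give $Y^{l+1}-\bar X_i=\Oo(h^{H/2})$. By induction this holds for all $l\le q$.

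On the segments between these iterates, the derivative of $G_i$ is $\Oo(1)$. H\"older's inequality and a second induction give $Y^{l+1}-Y^l=\Oo(h^{H/2+lH})$. By Taylor's theorem,
\begin{equation}\label{Local}
 \Psi-G(Y^{q+1})=\big(G_i(Y^q)-G(Y^q)\big)+\big(G(Y^q)-G(Y^{q+1})\big)=\Oo(h^{H(q+1)/2})=\Oo(\eps).
\end{equation}

\emph{Global error.} For $t\in[t_i,t_{i+1})$ put $Y_t=Y^{q+1}(t)$ and $\chi_t=1_{A_i}$. By \eqref{Unroll},
\[
 Y_t=x_0+\int_0^t\hat S(t-s)\Psi_s\dd\bW^K_s+\varrho_i(t).
\]
The process $\chi$ is adapted and nonincreasing. On $\{\chi_t=1\}$ we may therefore insert $\chi_s$ into this integral and into those of \eqref{Eq}. The function $e(t)=\|\chi_t(Y_t-X_t)\|_{p'}$ is bounded. By \eqref{Shat}, \eqref{BDG}, \eqref{Local} and the Lipschitz continuity of $G$,
\[
 e(t)^2\le C\bar\eps^{\,2}+C\int_0^t\|\hat S(t-s)\|^2e(s)^2\dd s .
\]
We have $\int_0^1\exp(-\mu t)\|\hat S(t)\|^2\dd t\le C\mu^{-2H}+2\eps^2$. Multiply the inequality by $\exp(-\mu t)$ and take the supremum over $t$. For a large fixed $\mu$ and small $\eps$, the last term is absorbed, and we obtain $e(t)\le C\bar\eps$.

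In particular, $\|\chi_s(\Psi_s-G(X_s))\|_{p'}\le C\bar\eps$ and $\|\chi_s\Psi_s\|_{p'}\le C$. Inserting the first bound into \eqref{Unroll} gives
\begin{equation}\label{OnGood}
 \|1_{A_{i-1}}(\bar X_i-X_{t_i})\|_{p'}\le C\bar\eps,\qquad0\le i\le1/h .
\end{equation}

\emph{The exceptional event.} By \eqref{Unroll}, \eqref{BDG} and \eqref{Mod}, the variables $1_{A_{i-1}}\bar X_i$ and $1_{A_{i-1}}z_{i,\iota}$ are bounded in $L^{p'}$, and
\[
 \|1_{A_{i-1}}(Z_i(t)-\bar X_i)\|_{p'}\le Ch^H,\qquad t\in[t_i,t_{i+1}].
\]
If the second condition in \eqref{Good} holds, then $Z_i$ has Lipschitz constant at most $\eps^{-C}$. The third condition then follows from the bound $\frac12h^{H/2}$ at $\eps^{-C}$ equidistant points. Markov's inequality and a union bound yield
\[
 \mathrm{P}(\Omega\setminus A_{1/h-1})\le C_{p'}\,\eps^{-C}h^{Hp'/2},
\]
where the exponent $C$ depends on neither $p'$ nor $K$. Choose $p'$ so that this is at most $C\eps^{4p}$.

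On $A_{1/h-1}$ we have $\|\bar X_i\|\le1/\eps$ for all $i<1/h$. For $i=1/h$, this fails on $A_{1/h-1}$ with probability at most $C\eps^{p'}$, and we may take $p'\ge4p$. Thus, outside an event of probability $C\eps^{4p}$, we have $\hat X_i=\bar X_i$ and \eqref{OnGood} applies. On that event we use $\|\hat X_i\|\le1/\eps$ and H\"older's inequality. It contributes at most $C(\|X_{t_i}\|_{2p}+1/\eps)\eps^2\le C\eps$ to the $L^p$-error. This proves the error estimate.

\emph{Cost.} There are $1/h\le2\eps^{-\delta/3}$ time steps. Each needs at most $C(KJ)^C$ operations and one run of Algorithm~1, with $D\le C(KJ)^C$ and $\Lambda\le\eps^{-C}$. By Theorem~\ref{Thm1} with exponent $\delta/(3C')$, that run costs at most $C(K\log(1/\eps))^C\eps^{-\delta/3}$. Since $J\le C\log^2(2/\eps)$, the total is at most $CK^{C_1}\eps^{-\delta}$. None of the exponents depends on $Q$.
\end{proof}

\end{document}
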